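\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bp}{\mathbf p}
\newcommand{\be}{\mathbf e}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bad}{\mathbf{Bad}}
\DeclareMathOperator{\dimh}{\dim_H}
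\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\title[Level sets in the $d$-dimensional Lagrange spectrum]{Strict monotonicity and continuity of the dimension of level sets in the $d$-dimensional Lagrange spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq2$, fix any norm on $\R^d$, and let $D(\eps)$ be the Hausdorff dimension of the set of points whose best approximation constant is exactly $\eps$. We show that $D(\eps)$ equals the dimension of the set of $\eps$-badly approximable points, and that it decreases strictly until it vanishes. When $d+1$ is prime we show that $D$ is continuous, so that each number in $(0,d]$ is the dimension of exactly one level set. For the other values of $d$ we obtain continuity wherever $D>(d-1)/2$. The proof steers bounded orbits in the space of lattices along the neutral directions of the flow.
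\end{abstract}
\maketitle

\section{Introduction}

Let $d\in\N$ and fix a norm $\|\cdot\|$ on $\R^d$. The \textit{best approximation constant} of $\bx\in\R^d$ is
\[
\Theta_d(\bx):=\liminf_{q\to\infty}q^{1/d}\min_{\bp\in\Z^d}\|q\bx-\bp\|.
\]
This function is bounded, by Dirichlet's theorem, and vanishes almost everywhere, by Khintchine's theorem. Its range $\cL_d$ is the \textit{$d$-dimensional Lagrange spectrum}. For $\eps\geq0$ put
\[
L_d(\eps):=\{\bx:\Theta_d(\bx)=\eps\},\qquad \Bad_d(\eps):=\{\bx:\Theta_d(\bx)\geq\eps\}.
\]
We study the function $D(\eps):=\dimh L_d(\eps)$, with the convention $\dimh\emptyset=0$.

For $d=1$, continued fractions give a detailed picture.
\begin{itemize}
\item The spectrum is discrete above $1/3$ \cite{Markoff} and contains an interval $[0,c]$, called Hall's ray \cite{Hall}.
\item Moreira \cite{Moreira} proved that $D(\eps)\to1$ as $\eps\to0$, and that $\dimh\Bad_1(\eps)$ is continuous in $\eps$. The latter function is constant across every gap of $\cL_1$.
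\item Moreira and Villamil \cite{MV} proved that on the interior of $\cL_1$ the function $D$ is strictly decreasing and agrees with $\dimh\Bad_1(\eps)$.
\end{itemize}

\subsection{The $d$-dimensional Lagrange spectrum}
From now on $d\geq2$. We are concerned with two questions.

\begin{ques}[{\cite[Question 2]{Ward}, \cite[\S1.3]{CWZ}}]
How does $D(\eps)$ depend on $\eps$?
\end{ques}

\begin{ques}[{\cite[\S1.3]{Simmons}, see also \cite{YZ}}]\label{q:cont}
Is $\eps\mapsto\dimh\Bad_d(\eps)$ continuous?
\end{ques}

Akhunzhanov and Moshchevitin \cite{AM,Akh} constructed points with $\Theta_d$ in prescribed short windows near the origin. For the Euclidean norm and small $\eps$, Ward \cite[Theorem 1.1]{Ward} showed that the points with $\Theta_d\in[\eps,\eps(1+\delta\eps^d)]$ have positive dimension for a suitable $\delta$, and that this dimension tends to $d$ if $\delta\to\infty$ as $\eps\to0$. Kleinbock \cite{Kleinbock} showed that $\cL_d$ is dense in $[0,\sup\Theta_d]$. Cheung, Wang and Zhang \cite{CWZ} found a Hall ray for $d=2$. Wei and Yang \cite{WY} found one for every $d$, also with weights, and proved that $D(\eps)\geq d-O(1/\log\eps^{-1})$ for small $\eps$.

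Our main theorem covers all values of $\eps$. Let
\[
\eps_*:=\sup\{\eps:\dimh\Bad_d(\eps)>0\}\in(0,\infty),
\]
and let $b_d+1$ be the largest proper divisor of $d+1$. Thus $b_d\leq(d-1)/2$, and $b_d=0$ when $d+1$ is prime.

\begin{theorem}\label{main}
Let $d\geq2$ and let $\|\cdot\|$ be any norm on $\R^d$.
\begin{enumerate}[(i)]
\item $D(\eps)=\dimh\Bad_d(\eps)$ for every $\eps\geq0$.
\item $D$ is strictly decreasing on $[0,\eps_*]$.
\item $\max\{D,b_d\}$ is continuous on $[0,\infty)$.
\end{enumerate}
In particular, if $d+1$ is prime then $D$ is a decreasing homeomorphism of $[0,\eps_*]$ onto $[0,d]$.
\end{theorem}

\begin{remark}
By (i), the points with $\Theta_d\in[\eps,\eps']$ have dimension exactly $D(\eps)$, however thin the window. Simmons' asymptotic formula for $\dimh\Bad_d(\eps)$ \cite[Theorem 1.3]{Simmons} now gives
\[
D(\eps)=d-\frac{d\operatorname{vol}\{\|\bx\|\leq1\}}{(d+1)\zeta(d+1)}\,\eps^d+o(\eps^d).
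\]
This contains \cite[Theorem 1.1]{Ward} and sharpens the unweighted case of \cite{WY}.
\end{remark}

\begin{remark}
Parts (i) and (ii) extend the theorem of \cite{MV} to every dimension, with no restriction on $\eps$. Part (iii) answers Question~\ref{q:cont} when $d+1$ is prime. When $d+1$ is composite we do not prove continuity in the range $D\leq b_d$; see \S\ref{sec:further}.
\end{remark}

The proof compares $D$ with the entropy of a diagonal map on compact sets of lattices. Each time two orbit segments are joined, an error appears in the centraliser of the map, and these errors never decay. Two ingredients control them. The first, Proposition~\ref{prop:structure}, says that a compactly supported measure of positive entropy spreads in all stable and unstable directions unless it comes from a number field. The second, Proposition~\ref{prop:steer}, uses commutators of stable and unstable displacements to correct the errors at an exponential rate.

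Several ideas are borrowed. The commutators are those of the high entropy method \cite{EK}, and the counting is in the spirit of \cite{BPS}. Lemma~\ref{lem:bilinear} is a fractal uncertainty principle, proved by Dolgopyat's method as in Dyatlov and Jin \cite{DJ}; as in Khalil \cite{Khalil}, non-concentration is assumed only at most scales. Section~\ref{sec:cont} adapts Katok's construction of horseshoes \cite{Katok}. To reach an exact level we use a continuous family of compact invariant sets, as in \cite{CWZ}, and sparse exceptional stages, as in \cite{Moreira,Ward,WY}.

\section{A dynamical framework for the level sets}

\subsection{The space of lattices}
Let $G=\SL_{d+1}(\R)$ and let $\cX$ be the space of unimodular lattices in $\R^{d+1}$. Write $v=(v_+,v_-)\in\R^d\times\R$, identify $\R^d$ with $\R^d\times\{0\}$, and put $\be=(0,\dots,0,1)$. Euclidean norms are denoted by $|\cdot|$. We give $G$ the corresponding right-invariant Riemannian metric and $\cX$ the quotient metric. For $g\in G$, we write $|g|$ for the distance from $g$ to $1$. Put
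\[
a_t=\begin{pmatrix}e^{\frac t{d+1}}I&0\\0&e^{-\frac{dt}{d+1}}\end{pmatrix},\quad
u(\bx)=\begin{pmatrix}I&\bx\\0&1\end{pmatrix},\quad
s(\by)=\begin{pmatrix}I&0\\\by^T&1\end{pmatrix},
\]
and $a=a_1$. Then $au(\bx)a^{-1}=u(e\bx)$ and $as(\by)a^{-1}=s(e^{-1}\by)$. Let $Z$ be the centraliser of $a$. Every small $g$ factors uniquely as $u(\bx)\xi(g)s(\by)$ with $\xi(g)\in Z$, and
\begin{equation}\label{eq:comm}
\xi\big(s(\by)u(\bx)\big)=1+[\bx,\by]+O(|\bx|^2|\by|^2),\qquad[\bx,\by]:=\diag(-\bx\by^T,\bx\cdot\by).
\end{equation}

Define $F(v)=\|v_+\||v_-|^{1/d}$ and
\[
f(\Lambda)=\min_{0\leq t\leq1}\ \min_{0\neq v\in a_t\Lambda}\max\{\|v_+\|,|v_-|\}^{1+1/d}.
\]
The function $f$ is locally Lipschitz, and $\{f\geq\eps\}$ is compact for $\eps>0$. The infimum of $\max\{\|v_+\|,|v_-|\}^{1+1/d}$ along the $a_t$-orbit of $v$ is $F(v)$. This gives Dani's correspondence \cite{Dani}, in the form
\begin{equation}\label{eq:dani}
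\Theta_d(\bx)=\liminf_{n\to\infty}f\big(a^nu(\bx)\Z^{d+1}\big).
\end{equation}
For a compact $a$-invariant set $Y$ put
\[
m(Y):=\min_Yf=\inf\{F(v):0\neq v\in p,\ p\in Y\}.
\]
For $\eps>0$ let $\cX_\eps=\{\Lambda:f(a^n\Lambda)\geq\eps\text{ for all }n\in\Z\}$. Let $H(\eps)$ be the topological entropy of $a$ on this compact set, or $0$ if the set is empty.

The \textit{Bowen $(n,\theta)$-ball} about $p$ consists of the $q$ with $\dist(a^ip,a^iq)<\theta$ for $0\leq i\leq n$. For orbits in a fixed compact set and small $\theta$, its points satisfy
\begin{equation}\label{eq:bowen}
q=u(\bx)zs(\by)p,\qquad z\in Z,\quad|\bx|\ll\theta e^{-n},\quad|z|,|\by|\ll\theta,
\end{equation}
and the converse holds up to constants. So such a ball is covered by boundedly many Bowen balls of any given smaller radius, and $a$ is entropy-expansive \cite{Bowen}. It follows that the entropy of a compact invariant set $Y$ can be computed with any fixed small $\theta$, and that $Y$ carries an ergodic measure of maximal entropy. By submultiplicativity, for every $n$,
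\begin{equation}\label{eq:cover}
\text{a cover of $Y$ by Bowen $(n,\theta)$-balls has at least $e^{nh_{\rm top}(Y)}$ members.}
\end{equation}

\begin{lemma}\label{lem:upper}
The function $H$ is non-increasing and left-continuous. For every $\Lambda\in\cX$ and $\eps>0$,
\[
\dimh\{\bx:\liminf_nf(a^nu(\bx)\Lambda)\geq\eps\}\leq H(\eps).
\]
\end{lemma}

\begin{proof}
Given $\eta>0$, cover $\cX_\eps$ by $N\leq e^{n(H(\eps)+\eta)}$ Bowen $(n,\theta)$-balls. Their union is open, so it contains $\cX_{\eps'}$ for $\eps'$ near $\eps$, and \eqref{eq:cover} gives $H(\eps')\leq H(\eps)+\eta$. The union also contains all but finitely many points of any orbit with $\liminf f\geq\eps$. Record which ball is visited every $n$ steps. By \eqref{eq:bowen}, the set in the statement is a countable union of sets that are covered, for each $j$, by $N^j$ sets of diameter $O(e^{-nj})$.
\end{proof}

\subsection{Chains}
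A \textit{chain} is a finite or infinite sequence of lattices with $\Lambda_{i+1}=au(\bx_i)\Lambda_i$ for $i\geq0$. The vectors $\bx_i$ are its \textit{jumps}. It is a \textit{$\delta$-chain} if all $|\bx_i|<\delta$. Its \textit{address} $\bx=\sum e^{-i}\bx_i$ satisfies
\begin{equation}\label{eq:shadow}
a^nu(\bx)\Lambda_0=u\Big(\sum_{i\geq n}e^{n-i}\bx_i\Big)\Lambda_n.
\end{equation}
We call the left side the \textit{true orbit} of the chain. For a $\delta$-chain it stays within $2\delta$ of the chain.

We say that $\Lambda$ \textit{follows} $p$ with \textit{offset} $z\in Z$ and \textit{lag} $\by$ if $\Lambda=s(\by)zp$. Then $a\Lambda$ follows $ap$ with the same offset and with lag $e^{-1}\by$. Suppose that also $p=gq$, with $g,\by$ small and $|z|\ll1$. Factoring $s(\by)zg$ shows that a jump of size $O(|g|)$ turns $\Lambda$ into a lattice which follows $q$ with
\begin{equation}\label{eq:switch}
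\text{offset }\ z\xi(g)+O(|\by||g|)\qquad\text{and lag }\ O(|\by|+|g|).
\end{equation}
We call this \textit{switching} from $p$ to $q$.

\begin{lemma}\label{lem:cantor}
Let $0<10\delta\leq\theta$. Suppose that a family of infinite $\delta$-chains from $\Lambda_0$ is built in stages of two kinds.
\begin{itemize}
\item At a regular stage, each chain built so far is extended in finitely many ways, at least $e^{\alpha n}$ in number, by pieces of a common length $n$. Any two of these pieces are $\theta/2$ apart at some time. The length $n$ may depend on the chain, but is bounded.
\item At an exceptional stage, each chain is extended by a single piece.
\end{itemize}
If the exceptional pieces beginning before time $t$ have total length $o(t)$, uniformly, then the set of addresses has Hausdorff dimension at least $\alpha$.
\end{lemma}

\begin{proof}
Divide mass equally at each stage. If two chains are $\theta/2$ apart at a time at most $t$, then their true orbits are $\theta/10$ apart, so their addresses differ by at least $e^{-t}\theta/10$. Hence a set of smaller diameter has mass at most $e^{-\alpha t+o(t)}$. Apply the mass distribution principle.
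\end{proof}

\subsection{Proof of Theorem~\ref{main}}
In the rest of the paper $\nu$ is an ergodic $a$-invariant probability measure with compact support $Y$ and entropy $h>0$. Theorem~\ref{main} rests on the following two statements.

\begin{theorem}\label{thm:gain}
If $0<\eps<m(Y)$, then $H(\eps)>h$ and $D(\eps)\geq h$.
\end{theorem}

\begin{theorem}\label{thm:cont}
If $h>b_d$ and $\eps=m(Y)$, then $H(\eps+)\geq h$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} via Theorems~\ref{thm:gain} and~\ref{thm:cont}]
Let $0<\eps<\eps'$ with $H(\eps')>0$. Theorem~\ref{thm:gain}, applied to an ergodic measure of maximal entropy on $\cX_{\eps'}$, gives $H(\eps)>H(\eps')$ and $D(\eps)\geq H(\eps')$. With \eqref{eq:dani} and Lemma~\ref{lem:upper} we obtain
\begin{equation}\label{eq:sandwich}
H(\eps+)\leq D(\eps)\leq\dimh\Bad_d(\eps)\leq H(\eps)\qquad(\eps>0).
\end{equation}
By countable stability $\dimh\{\Theta_d>\eps\}\leq H(\eps+)\leq D(\eps)$. Since $D(0)=d$, this proves (i). If $0\leq\eps_1<\eps<\eps'<\eps_2\leq\eps_*$, then $D(\eps_1)\geq H(\eps)>H(\eps')\geq D(\eps_2)$. This proves (ii).

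If $H(\eps)>b_d$, then Theorem~\ref{thm:cont}, applied to an ergodic measure of maximal entropy on $\cX_\eps$, gives $H(\eps+)=H(\eps)$. As $H$ is left-continuous, $\max\{H,b_d\}$ is continuous on $(0,\infty)$. By \eqref{eq:sandwich} it equals $\max\{D,b_d\}$. Finally $D(0+)=\dimh\{\Theta_d>0\}=d$, by (i) and Schmidt's theorem \cite{Schmidt}.
\end{proof}

\section{Preliminaries for Theorems~\ref{thm:gain} and~\ref{thm:cont}}

\subsection{A bilinear estimate}
A \textit{tree measure} on a Euclidean space is a probability measure $\mu$ together with nested finite partitions of a set of full measure, indexed by levels $j\geq0$. The partition of level $0$ is trivial, and cells of level $j$ have positive measure and diameter at most $e^{-j}$. Fix $0<\sigma\leq1/7$. A cell $I$ of level $j$ is \textit{spread} if every linear form of norm one has variance at least $\sigma^2e^{-2j}$ under $\mu(\cdot\,|I)$. A point is \textit{$n$-spread} if at least nine tenths of its cells of levels $0,\dots,n$ are spread.

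\begin{lemma}\label{lem:bilinear}
There is $\kappa=\kappa(\sigma)\in(0,1)$ with the following property. Let $\mu,\mu'$ be tree measures and $B$ a real bilinear form with $e^{n-1}\leq\|B\|\leq e^n$. Let $\varphi,\psi$ be bounded by $1$ and vanish off the $n$-spread points. Then
\[
\Big|\iint e^{iB(x,y)}\varphi(x)\psi(y)\,d\mu(x)\,d\mu'(y)\Big|\ll_\sigma e^{-\kappa n}.
\]
Moreover, for every linear form $\chi$ of norm one and every $c\in\R$,
\begin{equation}\label{eq:slab}
\mu\{x:x\text{ is $n$-spread},\ |\chi(x)-c|\leq e^{-n}\}\ll_\sigma e^{-\kappa n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $r$ be a large integer depending on $\sigma$. Choose points $x_I\in I$ and $y_J\in J$ in the cells of $\mu$ and $\mu'$. For $I$ of level $j$ put
\begin{gather*}
\Psi_J(x)=\int e^{iB(x,y-y_J)}\psi(y)\,d\mu'(y|J),\\
N(I,J)=\sup_{\operatorname{conv}I}\max\{|\Psi_J|,e^{r/2-j}|\nabla\Psi_J|\}.
\end{gather*}
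Let $I,J$ have levels $j,n-j$, and let $I',J'$ run over their subcells $r$ levels down. We claim that
\begin{equation}\label{eq:step}
\sum_{I'}\mu(I'|I)N(I',J)^2\leq R^2:=\sum_{J'}\mu'(J'|J)N(I,J')^2,
\end{equation}
and that the right side gains a factor $\lambda=\lambda(\sigma)<1$ when both $I$ and $J$ are spread.

We have $\Psi_J=\sum\mu'(J'|J)e^{iB(\cdot,y_{J'}-y_J)}\Psi_{J'}$. So $|\Psi_J|\leq R$ and $|\nabla\Psi_J|\leq2e^jR$ on $\operatorname{conv}I$, which proves \eqref{eq:step}. For $x\in I'$ the same formula gives
\[
N(I',J)\leq\Big|\int e^{iB(x-x_I,y-y_J)}c(y)\,d\mu'(y|J)\Big|+O(e^{-r/2}R),
\]
where $c=e^{iB(x_I,y_{J'}-y_J)}\Psi_{J'}(x_I)$ on $J'$. The function $c$ has $L^2$ norm at most $R$. Let $T$ be the integral operator in the last display. Take independent samples $x,x'$ from $I$ and $y,y'$ from $J$, and note that $|B(x-x',y-y')|\leq1$. If both cells are spread, then
\begin{align*}
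\|T\|^4\leq\operatorname{tr}(T^*T)^2&=\mathbb E\cos B(x-x',y-y')\\
&\leq1-\tfrac13\mathbb E\,B(x-x',y-y')^2\leq1-\sigma^4/6.
\end{align*}
For large $r$ this proves the claim.

For large $n$, an $n$-spread point has spread cells at two thirds or more of the levels in a residue class modulo $r$, for more than half of the classes. Split each of $\varphi,\psi$ into $2^r$ parts according to these classes. We may then assume that one class, consisting of $K\asymp n/r$ levels $j\in[0,n]$, has this property on the support of $\varphi$, while the corresponding levels $n-j$ have it on the support of $\psi$. Let $\alpha(I)$ and $\beta(J)$ count the spread strict ancestors at these respective levels, and put
\[
\Phi_j=\sum\mu(I)\mu'(J)\lambda^{\beta(J)-\alpha(I)}N(I,J)^2,
\]
summed over $I$ of level $j$ and $J$ of level $n-j+r$. The factor gained in \eqref{eq:step} is at most $\lambda^{w-1}$, where $w\in\{0,1,2\}$ is the number of spread cells among $I,J$. Hence $\Phi_{j+r}\leq\lambda^{-1}\Phi_j$. For the first $j$ in the class, $\Phi_j\leq\lambda^{2K/3}$. For the last, the square of our integral is at most $\lambda^{2K/3}\Phi_{j+r}$, by Cauchy--Schwarz. So this square is at most $\lambda^{K/3}$.

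For \eqref{eq:slab}, let $\mu'$ be Lebesgue measure on $[0,1]$ with dyadic cells, all of which are spread. Take $B=e^n\chi(x)y$ and $\psi=e^{-ie^ncy}$, and let $\varphi$ be the indicator of the set in question. On that set the integrand has real part at least $\cos1$.
\end{proof}

\subsection{Regular sets}
Fix a finite partition $\cP$ of a neighbourhood of $Y$ into very small sets, such that the $r$-neighbourhood of their boundaries has measure $O(r)$. For an interval $I\subset\Z$ put $\cP_I=\bigvee_{i\in I}a^{-i}\cP$. We call the atom $\cP_I(p)$ the \textit{name} of $p$ on $I$. Let $\cA_0^+(p)$ consist of the points $u(\bx)p$, with $\bx$ small, that have the name of $p$ on $(-\infty,0]$. Define $\cA_0^-$ in the same way using $s(\by)$ and $[0,\infty)$, and put $\cA_j^\pm=a^{-j}\cA_0^\pm$. Then
\[
\cA^+_{j+1}=\cA_j^+\vee\cP_{\{j+1\}},\qquad\cA^-_{j-1}=\cA^-_j\vee\cP_{\{j-1\}}.
\]
By Borel--Cantelli, $\cA_0^\pm(p)$ is a neighbourhood of $p$ in its leaf for almost every $p$. For such partitions, the conditional entropies of $\cA_1^+$ given $\cA_0^+$, and of $\cA^-_{-1}$ given $\cA_0^-$, both equal $h$. See \cite[\S3.1 and Corollary 5.3]{LY}, or \cite[\S7]{EL} for homogeneous spaces. We discard invariant null sets without comment.

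Parametrise $\cA_i^+(p)$ by the vectors $\bx$ with $a^iq=u(\bx)a^ip$. Let $V^+(p)\subset\R^d$ be the direction of the affine span of the support of $\nu(\cdot\,|\cA_0^+)(p)$. Since $V^+(ap)\subset V^+(p)$, ergodicity shows that $V^+(p)=V^+$ is almost everywhere constant. It is non-zero because $h>0$. Define $V^-$ similarly. Each $\nu(\cdot\,|\cA_i^\pm)$ is a tree measure on $V^\pm$, whose cells of level $j$ are atoms of $\cA^\pm_{i\pm j}$. Fix $\sigma$ so small that, for each sign, the set where the atom of $\cA_0^\pm$ is spread has measure greater than $9/10$.

A set $\Omega\subset Y$ is \textit{regular} if the following hold as $T\to\infty$, uniformly for $p\in\Omega$ and $-T\leq i\leq j\leq T$.
\begin{itemize}
\item[(R1)] $\nu(\cP_{[i,j]}(p))\geq e^{-h(j-i)-o(T)}$. In particular, the points of $\Omega$ have at most $e^{h(j-i)+o(T)}$ names on $[i,j]$.
\item[(R2)] The conditional measure of $\cP_{[i,j]}(p)$ in $\cA_i^+(p)$, and also in $\cA_j^-(p)$, is at most $e^{-h(j-i)+o(T)}$.
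\item[(R3)] The point $p$ is $n$-spread in $\cA_i^\pm(p)$ whenever $o(T)\leq n\leq T$.
\end{itemize}
Countably many regular sets cover almost all of $Y$. Indeed, (R2) and (R3) concern Birkhoff sums, so they follow from the theorems of Birkhoff and Egorov. For (R1), use the Shannon--McMillan--Breiman theorem from the last visit before time $i$ to a set on which that theorem holds uniformly. This visit occurs at time $i-o(T)$.

\section{The arithmetic of a measure of positive entropy}

Put
\[
E=V^+\oplus\R\be,\qquad E'=\{v\in\R^d:\by\cdot v=0\text{ for all }\by\in V^-\},
\]
and $k=\dim E\geq2$. Passing to dual lattices interchanges $a$ with $a^{-1}$, $V^+$ with $V^-$, and $E$ with $(E')^\perp$. We refer to this symmetry as duality.

\begin{proposition}\label{prop:structure}
We have $\R^{d+1}=E\oplus E'$. There is a matrix $\omega$ which commutes with $a$, maps every lattice of $Y$ into itself, has $E$ as an eigenspace and preserves $E'$. The algebra $K=\Q[\omega]$ is a field of degree $(d+1)/k$. If $p,gp\in Y$ and $g$ is small, then $g$ commutes with $\omega$. Moreover $h\leq k-1$.
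\end{proposition}

We first produce many automorphisms of a typical lattice that almost preserve $E$ and $E'$. Given $A,\delta>0$, call $g\in G$ \textit{$n$-good} if $|g|<\delta$ and $gE,gE'$ are within $e^{-An}$ of $E,E'$ respectively. In this section $\eta=1/(2d)$.

\begin{lemma}\label{lem:returns}
Fix $A,\delta>0$. For almost every $p$, all large $n$, and every linear form $\chi$ of norm one on $V^+$, there are $\bx\in V^+$ and an $n$-good $g$ with
\[
u(\bx)gp=p,\qquad|\bx|\leq e^n,\qquad|\chi(\bx)|\geq e^{(1-\eta)n}.
\]
The same holds for $V^-$, with $gs(\by)p=p$.
\end{lemma}

\begin{proof}
Let $\Omega_0$ be a regular set of small diameter. Write its points as $p=g_po$, with $o$ fixed and $|g_p|<\delta/2$. Put $E_p=g_p^{-1}E$ and $E'_p=g_p^{-1}E'$. For $c>0$ let $\Omega\subset\Omega_0$ be the set where both $\nu(\Omega_0|\cA_0^\pm)\geq c$. It suffices to treat almost every $p\in\Omega$.

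We claim that $\{E_p:p\in\Omega\}$ has box dimension zero. Suppose that $E_{p_1},\dots,E_{p_N}$ are $e^{-n/2}$-separated. For a name $w$ on $[0,n]$, let $\mu_i(w)$ be the conditional measure of $w\cap\Omega_0$ in $\cA_0^+(p_i)$. A point $q=u(\bx)p_i\in\Omega_0$ of this atom has $g_q^{-1}\be=g_{p_i}^{-1}(-\bx,1)\in E_{p_i}$. If its name is charged by $\mu_j$, then by \eqref{eq:bowen} this vector is within $O(e^{-n})$ of $E_{p_j}$. For $j\neq i$ this confines $\bx$ to a slab of width $O(e^{-n/2})$ in $V^+$. By Cauchy--Schwarz, (R1)--(R3) and \eqref{eq:slab},
\[
(cN)^2\leq e^{hn+o(n)}\sum_{i,j,w}\mu_i(w)\mu_j(w)\leq e^{o(n)}\big(N+N^2e^{-\kappa n/2}\big).
\]
So $N\leq e^{o(n)}$, as claimed. By duality the same holds for $E'_p$.

Hence $\Omega$ splits into $e^{o(n)}$ classes on which $E_p$ and $E_p'$ vary by at most $e^{-(A+1)n}$. The points $p$ whose class has conditional measure less than $e^{-\kappa\eta n/2}$ in $\cA^+_{-n}(p)$ form a set of measure at most $e^{-\kappa\eta n/2+o(n)}$. By Borel--Cantelli, almost every $p$ avoids this set for all large $n$. On the other hand, by \eqref{eq:slab} the points $u(\bx)p\in\Omega$ of this atom with $|\chi(\bx)|<e^{(1-\eta)n}$ have conditional measure $O(e^{-\kappa\eta n})$. So the class of $p$ contains a point $q=u(-\bx)p$ with $\bx$ as required, and we take $g=g_qg_p^{-1}$. The stable case is identical.
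\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
We use Lemma~\ref{lem:returns} with $\delta$ small and $A$ large.

\textit{Step 1: $V^+\not\subset E'$.} Suppose otherwise, so that $V^+=E\cap E'$. Put $t_i=Q^in$ for $1\leq i\leq d+1$, where $Q=Q(d)$ is a large integer. For large $n$ there is a $p$ such that the conclusion of Lemma~\ref{lem:returns} holds at every $a^{t_i}p$. This gives non-zero endomorphisms
\[
N_i=a^{-t_i}u(\bx_i)g_ia^{t_i}-1
\]
of the lattice $p$. Each $g_i$ is within $O(e^{-An})$ of a matrix preserving the flag $V^+\subset E\subset\R^{d+1}$. On the three successive quotients of this flag, $u(\bx_i)$ acts trivially and $a$ acts by scalars. So, if $A$ is large in terms of $Q$, every non-empty product of at most $(d+1)^2$ of the $N_i$ has trace $O(\delta)$. These traces are integers, so they vanish. The products span the non-unital algebra generated by the $N_i$, which therefore consists of nilpotent matrices. By Engel's theorem the images of the $N_i$ lie in a common hyperplane.

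The image of $N_i$ contains a non-zero $v_i\in p$ with $|a^{t_i}v_i|\ll e^n$. For $i\leq d$ there is a non-zero vector $w$ of the dual lattice, orthogonal to $v_1,\dots,v_i$, with $|w|\ll e^{2dt_i}$. The orbit of the dual lattice is bounded, so $|w_-|\gg|w|^{-d}$. Also $|(v_{i+1})_+|\ll e^{n-t_{i+1}/(d+1)}$, and hence $|(v_{i+1})_-|\gg1$. For large $Q$ it follows that $w\cdot v_{i+1}\neq0$. Thus $v_1,\dots,v_{d+1}$ are linearly independent, a contradiction.

\textit{Step 2: for almost every $p$, the space $E$ is defined over $\overline\Q$ in a basis of $p$.} By Step 1 and Lemma~\ref{lem:returns}, for all large $n$ the lattice $p$ has an automorphism
\[
R=g's(\by)u(\bx)g,\qquad|\bx|,|\by|\leq e^n,\quad|\bx\cdot\by|\gg e^{(2-2\eta)n},
\]
with $\bx\in V^+$ and with $g,g'$ both $n$-good. Then $R/(\bx\cdot\by)=\be\be^T+O(\delta)$. This matrix has a simple dominant eigenvalue, with eigenvector $v=\be+O(\delta)$. It is also within $O(e^{-(A-2)n})$ of a matrix preserving $E$, whose dominant eigenvector lies in $E$ because $\be\in E$. Hence $\dist(v,E)\ll e^{-(A-2)n}$.

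Next choose automorphisms $R_i=u(\bx_i)g_i$, for $1\leq i<k$, with each $\bx_i$ at distance at least $e^{(1-\eta)n}$ from the span of its predecessors. We have $R_iv=c_i\bx_i+O(1)$ with $c_i\asymp1$, so $|v\wedge R_1v\wedge\dots\wedge R_{k-1}v|\geq1$. Therefore these $k$ vectors span a space $E_n$ within $e^{-(A-C)n}$ of $E$. Here and in the next sentences $C,C'$ depend only on $d$.

In a basis of $p$, the matrices $R,R_i$ are integral with entries $O(e^{2n})$. So $E_n$ has Pl\"ucker coordinates which are integers of a field of degree at most $d+1$, with all conjugates bounded by $e^{Cn}$. By Liouville's inequality, $E_n$ and $E_{n+1}$ are either equal or at least $e^{-C'n}$ apart. For large $A$ they must be equal. So $E_n$ is eventually constant, and equals $E$.

\textit{Step 3: the field.} There are only countably many algebraic subspaces. So $E_p$, defined as in the proof of Lemma~\ref{lem:returns}, is constant on a set of positive measure. By recurrence there are a point $p$ with dense orbit in $Y$ and times $n_i\to\infty$ such that $a^{n_i}p=g_ip$, with $g_i\to1$ and $g_iE=E$. The automorphisms
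\begin{equation}\label{eq:gamma}
\gamma_i=g_i^{-1}a^{n_i}
\end{equation}
of $p$ preserve $E$, and $e^{-n_i/(d+1)}\gamma_i\to\diag(I,0)$. For large $i$, exactly one eigenvalue of $\gamma_i$ lies in the closed unit disc. Every monic integral factor of the characteristic polynomial has such a root, so this polynomial is irreducible.

The $\Q$-algebra $\mathcal B$ generated by $\{\gamma_i\}_{i\geq i_0}$ is independent of $i_0$ for large $i_0$. It acts irreducibly on $\Q p$, and its commutant $K$ is a subfield of $\Q[\gamma_i]$. By the double centraliser theorem, $\mathcal B=\operatorname{End}_K(\Q p)$. Choose a generator $\omega$ of $K$ with $\omega p\subset p$. It commutes with the limit $\diag(I,0)$, hence with $a$. So it preserves every lattice in the orbit closure $Y$. If $q,gq\in Y$ with $g$ small, then $g^{-1}\omega g-\omega$ is a small endomorphism of $q$, and so it is zero.

Let $W$ be the eigenspace of $\omega$ containing $\be$, and let $W'\subset\R^d$ be its invariant complement. Then $\dim W=(d+1)/[K:\Q]$, and $W=(\mathcal B\otimes\R)\be\subset E$. Conversely, $V^+$ is spanned by small $\bx$ with $u(\bx)Y\cap Y\neq\emptyset$. These $u(\bx)$ commute with $\omega$, so $\bx\in W$. Hence $E=W$. In the same way $V^-\perp W'$, so that $W'\subset E'$ and $\dim V^-\leq\dim V^+$. Duality gives the opposite inequality, and so $E'=W'$.

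Finally, $u(\bx)$ commutes with $\omega$ only for $\bx\in V^+$. So $Y$ is covered by $O(e^{(k-1)n})$ Bowen $(n,\theta)$-balls, and $h\leq k-1$.
\end{proof}

\section{Steering the offset}

Let $M=\SL(E)$, acting trivially on $E'$, and let $Z_M$ be the identity component of $M\cap Z$. By Proposition~\ref{prop:structure}, its Lie algebra $\fz_M$ is spanned by the $[\bx,\by]$ with $\bx\in V^+$ and $\by\in V^-$. Fix a regular set $\Omega$ of positive measure, and write $\rho=e^{-n}$.

\begin{proposition}\label{prop:steer}
There are $A,n_0\in\N$ and $\Omega'\subset\Omega$ of positive measure with the following property. Let $p\in\Omega'$, $n\geq n_0$ and $0\leq t\leq10An$, and let $X\in\fz_M$ with $|X|\leq\rho^{2.1}$. Suppose that $\Lambda$ follows $a^tp$ with offset $z$, where $|z|\leq1$, and with lag at most $\rho^3$. Then there is a chain of length $An$ from $\Lambda$ to a lattice which follows $a^{t+An}p$ with
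\[
\text{offset }\ z\big(1+X+O(\rho^{2.5})\big)\qquad\text{and lag }\ O(\rho^4).
\]
Its jumps are $O(\rho)$ and come from switches between points of $Y$. Its $i$th term lies within $O(\rho)$ of $za^{t+i}\Omega$.
\end{proposition}

The next lemma describes the offsets that a single switch can produce. Property (b) will make sums of such offsets smoothly distributed, and property (c) will keep their density from vanishing at the origin.

\begin{lemma}\label{lem:block}
Given $C_0,\eta>0$ there is $A_0\in\N$ such that the following holds for every $C_1$ and all large $n$. Let $0\leq t_0\leq C_1n$, and let $U\subset\Omega$ with $\nu(U)\geq e^{-C_0n}$. Then there are a time $t\in[t_0+3n,t_0+(A_0-3)n]$ and a finitely supported measure $\mu$ of mass at most $1$, on a fixed bounded subset of $\fz_M$, such that:
\begin{enumerate}[(a)]
\item for each $X\in\operatorname{supp}\mu$ there are $p',q'\in U$ with $a^tp'=ga^tq'$, where $|g|\ll\rho$ and $\xi(g)=1+\rho^2X+O(\rho^4)$;
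\item $|\widehat\mu(\chi)|\ll|\chi|^{-\kappa}$ for $e^{\eta n}\leq|\chi|\leq e^n$;
\item $\mu\geq e^{-6\eta n}\mu'$ for a probability measure $\mu'$ with $\widehat{\mu'}\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Choice of the time.} Put $\lambda=\nu(\cdot\,|U)$ and $\varphi_j^\pm=\nu(U|\cA_j^\pm)$. By Jensen's inequality, $\int\log\varphi_j^\pm\,d\lambda$ lies in $[-C_0n,0]$ and does not decrease when the partition is refined. Consider times $t$ spaced $2n$ apart. If $A_0$ is large, then for one of them both ratios
\[
r^\pm=\varphi^\pm_{t\pm3n}/\varphi^\pm_{t\pm n}
\]
satisfy $\int\log r^\pm\,d\lambda\leq\eta n/100$. Since $\int(r^\pm)^{-1}d\lambda\leq1$, the negative part of $\log r^\pm$ has integral at most $1$. By Markov's inequality, the set $U'\subset U$ where both $r^\pm\leq e^{\eta n}$ has $\lambda(U')\geq0.9$. If an atom $I'$ of $\cA^\pm_{t\pm3n}$ meets $U'$ and lies in the atom $I$ of $\cA^\pm_{t\pm n}$, then
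\begin{equation}\label{eq:ratio}
\nu(I'|I)=\lambda(I'|I)/r^\pm\geq e^{-\eta n}\lambda(I'|I).
\end{equation}
The set $U''\subset U'$ where $\lambda(U'|\cA^-_{t-n})\geq1/2$ has $\lambda(U'')\geq0.7$. Fix an atom $I$ of $\cA^+_{t+n}$ with $\lambda(U''|I)\geq1/2$.

\textit{The measure.} Choose a point $p_i\in U''$ in each atom of $\cA^+_{t+3n}$ that meets $I\cap U''$. Let $\alpha_i$ be the $\nu(\cdot\,|I)$-measure of that atom. For each name $w$ on $[t-3n,t-n]$ that occurs in $U'\cap\cA^-_{t-n}(p_i)$, choose a point $p_{iw}$ of this set with that name. Let $\beta_{iw}$ be the conditional $\nu$-measure of $w$ in $\cA^-_{t-n}(p_i)$. For all other $w$ put $\beta_{iw}=0$. Write
\[
a^tp_i=u(\rho\bx_i)a^tp_1,\qquad a^tp_{iw}=s(\rho\by_{iw})a^tp_i,
\]
so that $|\bx_i|,|\by_{iw}|\leq1$. Let $W$ be the number of names $w$ that occur. By \eqref{eq:ratio}, (R1) and (R2),
\begin{equation}\label{eq:weights}
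\sum_i\alpha_i,\ \sum_w\beta_{iw}\geq\tfrac12e^{-\eta n},\qquad\beta_{iw}\leq e^{-2hn+o(n)},\qquad W\leq e^{2hn+o(n)}.
\end{equation}
The points $p_{iw}$ and $p_{jw}$ have the same name on $[t-3n,t]$. At time $t$ they differ by $s(\rho\by_{iw})u(\rho\bx_i-\rho\bx_j)s(-\rho\by_{jw})$, whose lower left block is $\rho(\by_{iw}-\by_{jw})^T+O(\rho^3)$. By \eqref{eq:bowen} for $a^{-1}$, this block is $O(\rho^3)$. So $\by_{iw}=\by_w+O(\rho^2)$, where $\by_w\in V^-$ is independent of $i$. Define
\[
\mu=\sum_{i,j,w}\alpha_i\alpha_j\beta_{iw}\,\delta_{[\bx_i-\bx_j,\by_w]}.
\]

\textit{The three properties.} Property (a) follows from \eqref{eq:comm}, with $p'=p_{iw}$ and $q'=p_j$.

For (b), fix $i$. Up to an error $O(|\chi|\rho^2)$, the sum over $j,w$ is an integral of the kind in Lemma~\ref{lem:bilinear}, for the tree measures on $I$ and $\cA^-_{t-n}(p_i)$. The form is $\pm\chi([\cdot,\cdot])$, of norm comparable to $|\chi|$. The functions are supported on cells of level $2n$ that meet $\Omega$, so (R3) supplies the hypothesis.

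For (c), put $b=e^{-\eta n}/(4W)$ and
\[
\pi_w=\sum_{i:\ \beta_{iw}\geq b}\alpha_i\delta_{[\bx_i,\by_w]}.
\]
Then $\mu\geq b\sum_w\pi_w*\check\pi_w$, where $\check\pi_w$ is the reflection of $\pi_w$. The right side has non-negative Fourier transform. By \eqref{eq:weights}, each $i$ has $\beta_{iw}\geq b$ for at least $e^{2hn-\eta n-o(n)}$ names $w$. So the masses of the $\pi_w$ sum to at least $e^{2hn-2\eta n-o(n)}$. By Cauchy--Schwarz, $b\sum_w\pi_w*\check\pi_w$ has mass at least $e^{-5\eta n-o(n)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steer}]
Note that $\dim\fz_M\leq d^2$. Choose $N\in\N$ with $\kappa N\geq d^2+2$, and $\eta$ with $(6N+d^2+1)\eta<1/10$. Put $C_0=8\dim G+1$ and $A=NA_0$.

For each $n$, partition $Y$ into $O(\rho^{-4\dim G})$ sets of diameter at most $\rho^4$. For each $t_0\leq11An$, classify the points $p\in\Omega$ by the sets containing $a^{t_0}p$ and $a^{t_0+A_0n}p$. The classes of measure less than $e^{-C_0n}$ have total measure $O(e^{-n})$. Let $\Omega'$ be what remains after removing them for all $n\geq n_0$ and all such $t_0$. For large $n_0$ it has positive measure.

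Let $p\in\Omega'$, and cut $[t,t+An]$ into $N$ blocks of length $A_0n$. In each block apply Lemma~\ref{lem:block} to the class of $p$. This gives measures $\mu_1,\dots,\mu_N$. Let $\phi$ be a smooth, compactly supported probability density on $\fz_M$ with $\widehat\phi\geq0$. Let $\phi_n$ be its rescaling to scale $\rho^{1/2}$, and put $\Phi=\phi_n*\mu_1*\dots*\mu_N$. Fourier inversion, (b) and the rapid decay of $\widehat\phi$ give
\[
|\nabla\Phi|\ll e^{(d^2+1)\eta n}.
\]
The transforms in (c) are non-negative, and exceed $1/2$ on a fixed ball. Hence $\Phi(0)\gg e^{-6N\eta n}$. So $\Phi>0$ on the ball of radius $\rho^{0.1}$ about the origin. In particular there are $X_l\in\operatorname{supp}\mu_l$ with
\[
\rho^2(X_1+\dots+X_N)=X+O(\rho^{2.5}).
\]

In the $l$th block let $p',q'$ be the points that (a) attaches to $X_l$. Switch from the orbit of $p$ to that of $p'$ at the first step, from $p'$ to $q'$ at the time given by the lemma, and from $q'$ back to $p$ at the last step. The first and last switches have size $O(\rho^4)$. By \eqref{eq:switch}, the block multiplies the offset by $1+\rho^2X_l+O(\rho^4)$ and ends with lag $O(\rho^4)$.
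\end{proof}

\section{Proof of Theorem~\ref{thm:gain}}

\subsection{The group of offsets}
Let $C\subset Z$ be the identity component of the group of elements of $G$ that commute with $\omega$ and are scalar on $E$. Near the identity, the centraliser of $\omega$ is the direct product $M\times C$. Write $c(g)$ for the $C$-component of a small element $g$ of this group.

Let $\Delta_\delta$ be the symmetric set of all $c(g)$ with $|g|<\delta$ and $gY\cap Y\neq\emptyset$. Let $\Sigma_\delta$ be the closure of the set of products of elements of $\Delta_\delta$ whose partial products all lie within $\delta$ of $1$.

\begin{lemma}\label{lem:cartan}
There is a connected Lie subgroup $S\subset C$, with Lie algebra $\fs$, such that $\exp X\in\Sigma_{O(|X|)}$ for all small non-zero $X\in\fs$, and $\log\Delta_\delta\subset\fs$ for small $\delta$.
\end{lemma}

\begin{proof}
We follow the proof of Cartan's closed subgroup theorem. Call a sequence $(c_i)$ admissible if $c_i\in\Sigma_{\delta_i}$ with $\delta_i\to0$. Admissible sequences form a group under termwise multiplication. Let $\fs$ be the set of limits of $t_i^{-1}\log c_i$, with $(c_i)$ admissible and $t_i\downarrow0$.

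Taking the powers $c_i^{\lfloor1/t_i\rfloor}$ proves the first assertion. It follows that $(\exp t_iX)$ is admissible for all $X\in\fs$ and $t_i\to0$. Products and commutators of such sequences show that $\fs$ is a Lie algebra.

If the second assertion fails, there is an admissible sequence $\exp X_i\exp X_i'$ with $X_i\in\fs$ and $0\neq X_i'\perp\fs$, both tending to zero. Then $(\exp X_i')$ is admissible. So a limit point of $X_i'/|X_i'|$ lies in $\fs\cap\fs^\perp$, which is impossible.
\end{proof}

Put $J=MS$ and $Z_J=Z_MS$, with their Lie group topologies. Put $J_\delta=\{\exp X:X\in\operatorname{Lie}J,\ |X|\leq\delta\}$. The group $J$ is normalised by $a$ and contains the three factors of each of its small elements. By Proposition~\ref{prop:structure} and Lemma~\ref{lem:cartan}, \textit{nearby points of $Y$ differ by small elements of $J$}.

\begin{lemma}\label{lem:connect}
Let $(z_\tau)_{0\leq\tau\leq1}$ be a path in $Z_J$ with $z_0=1$. For every $\delta>0$ there is $\delta'\in(0,\delta)$ such that for every $\delta''>0$ there is $\ell\in\N$ with the following property. Given $\Lambda\in J_{\delta'}Y$, $q\in Y$ and $\tau\in[0,1]$, some $\delta$-chain from $\Lambda$, of length at most $\ell$,
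\begin{itemize}
\item stays within $\delta$ of $\bigcup_{t\leq\tau}z_tY$,
\item passes within $\delta$ of every point of $z_\tau Y$, and
\item ends at a lattice $\Lambda'$ with $a^i\Lambda'\in J_{\delta''}a^iq$ for all $i\geq0$.
\end{itemize}
\end{lemma}

We call such a chain a \textit{$\tau$-connector} to $q$.

\begin{proof}
First consider $\delta$-chains which have jumps in $V^+$ and lie in the open $\delta$-neighbourhood of $Y$. Write $\Lambda\to\Lambda'$ if such chains lead from $\Lambda$ into $J_r\Lambda'$ for every $r>0$. A fixed sequence of jumps acts continuously along $J$-orbits, so this relation is transitive. It is also closed under limits of $\Lambda'$ along a $J$-orbit. For $z,z'\in Z_J$ write $z\Rightarrow z'$ if $\Lambda\to\Lambda'$ for all $\Lambda\in zY$ and $\Lambda'\in z'Y$. In the next two paragraphs all group elements are small compared with $\delta$.

Let $p=gq$ with $p,q\in Y$. By \eqref{eq:switch}, $zp\to z\xi(g)q'$ for every limit point $q'$ of the forward orbit of $q$. Letting $q$ tend to $p$ through $\nu$-generic points gives $z\Rightarrow z$. Then $z\Rightarrow z\xi(g)$ for every such $g$.

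Next let $X\in\fz_M$ be small. Apply Proposition~\ref{prop:steer} to $X/N$, repeated $N=\lceil\rho^{-2.1}\rceil$ times. The total error is $O(\rho^{0.4})$ and lies in $Z_J$. Letting $n\to\infty$ gives $z\Rightarrow z\exp X$. Since $\xi(g)\in Z_Mc(g)$, we get $z\Rightarrow zc$ for $c\in\Delta_r$ with $r$ small. The same then holds for $c\in\Sigma_r$, and so for all small $c\in S$. Thus $z\Rightarrow z'$ for all small $z,z'\in Z_J$. Moreover, after one jump any $\Lambda\in J_{\delta'}Y$ follows a point of $Y$ with a small offset in $Z_J$. So $\Lambda\to p$ for all $p\in Y$.

Multiplication by an element of $Z_J$ takes chains with jumps in $V^+$ to chains of the same kind. Apply the above, with a smaller $\delta$, along a fine subdivision of the path. We obtain a chain which travels to $z_\tau Y$, visits a fine net of this set, returns, and ends in $J_ra^{-1}q$, with $r$ as small as we wish. The same jumps serve for all nearby $(\Lambda,q,\tau)$, with $2r$ in place of $r$. So by compactness the length is bounded. One more step removes the unstable component and gives the third property.
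\end{proof}

\begin{lemma}\label{lem:escape}
We have $\inf_{z\in Z_J}m(zY)=0$.
\end{lemma}

\begin{proof}
Let $v$ be a non-zero vector of a lattice in $Y$. It suffices to make $F(zv)$ small. If $k\geq3$, choose $z\in Z_M$ which fixes the $V^+$-component of $v$ and has $z\be=\lambda\be$. Then $F(zv)=\lambda^{1/d}F(v)$, and we let $\lambda\to0$.

Let $k=2$. Over $\mathbb C$, the space $E'$ is a sum of two-dimensional eigenspaces $E_2,\dots,E_r$ of $\omega$. Together with $E$ they correspond to the embeddings of $K$. For large $i$, the element $\gamma_i$ of \eqref{eq:gamma} acts on $E'$ as a scalar times a small element of $S$. These $\gamma_i$ generate $\operatorname{End}_K(\Q p)$, so $S$ is irreducible on each $E_j$. By Lie's theorem, $\fs\otimes\mathbb C$ maps onto each $\mathfrak{pgl}(E_j)$.

The number $(\operatorname{tr}_K\gamma_i)^2/\det_K\gamma_i$ is large in the embedding attached to $E$, and close to $4$ in all the others. It therefore generates $K$, and its conjugates are distinct. So the projective representations of $S$ on the $E_j$ are pairwise non-isomorphic. By Goursat's lemma, $[\fs,\fs]\otimes\mathbb C=\bigoplus_{j\geq2}\mathfrak{sl}(E_j)$.

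Thus $S$ contains a product of copies of $\SL_2(\R)$ and $\SL_2(\mathbb C)$ which fixes $E$ and acts in the standard way on the summands of $E'$. This group moves $v$ arbitrarily close to its $E$-component $v_E$. Finally, the element $z=\diag(\lambda,\lambda^{-1})$ of $Z_M$ has $F(zv_E)=\lambda^{1-1/d}F(v_E)$. This tends to zero with $\lambda$, because $d\geq2$.
\end{proof}

Now let $0<\eps<m(Y)$, and fix a path in $Z_J$ with $z_0=1$ and $m(z_1Y)<\eps$. By \eqref{eq:cover}, for small $\theta$ and every $n$ there is a set $\cE_n\subset Y$ of at least $e^{hn}$ points, any two of which are $\theta$ apart at some time in $[0,n]$. A \textit{block} is a connector to some $q\in\cE_n$, with $\delta''=\delta'$, followed by $n$ steps without jumps. Blocks begin and end in $J_{\delta'}Y$, so they can be concatenated.

\subsection{Gaining entropy}
We prove that $H(\eps)>h$. The gain comes from the freedom to choose when to leave $Y$.

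Let $\tau$ be the first parameter with $m(z_\tau Y)=(\eps+m(Y))/2$. Then $z_\tau Y\not\subset Y$. Choose $\theta$ so small that some point of $z_\tau Y$ is at distance more than $\theta$ from $Y$. Choose $\delta\leq\theta/10$ so that $f>\eps$ within $3\delta$ of $\bigcup_{t\leq\tau}z_tY$. Let $\ell$ be given by Lemma~\ref{lem:connect}, and fix an integer $N\geq3\ell e^{h\ell}$.

Start from any lattice of $J_{\delta'}Y$. For each sequence $(n_i,q_i)_{i\leq j}$ with $n_i\in\{\ell,2\ell,\dots,N\ell\}$ and $q_i\in\cE_{n_i}$, form a chain of $j$ blocks, using $\tau$-connectors. The weights $e^{-h(n_1+\dots+n_j)}$ of these sequences sum to at least $N^j$. Classify the sequences by the lengths of their connectors and by $\sum n_i$. There are at most $\ell^jNj$ classes. So, for a fixed large $j$, one class has a common length $T\leq(N+1)\ell j$ and has at least
\[
e^{h(T-\ell j)}\frac{N^j}{\ell^jNj}\geq2^je^{hT}\geq e^{(h+c)T}
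\]
members, where $c=\log2/((N+1)\ell)$.

Take two members, and let $i$ be the first index at which they differ. Their $i$th connectors end at the same time. If $n_i=n_i'$, the chains become $\theta/2$ apart because $q_i\neq q_i'$. If $n_i<n_i'$, then $i<j$, since the total lengths agree. The first chain then completes its next connector while the second is still within $\delta$ of $Y$. So again they become $\theta/2$ apart.

Use these classes as the regular stages in Lemma~\ref{lem:cantor}. Every true orbit stays in $\{f>\eps\}$, so Lemma~\ref{lem:upper} gives $H(\eps)\geq h+c$.

\subsection{Reaching the exact level}
We prove that $D(\eps)\geq h$. Keep $\theta$ and $\delta$ as above, and fix $p\in Y$. The expanding horospheres $a^tu([0,1]^d)\Z^{d+1}$ equidistribute in $\cX$ \cite[Proposition 2.2.1]{KM}. So $a^{t_0}u(\bx_0)\Z^{d+1}=gp$ for some $t_0$ and $\bx_0$, with $g$ as small as we wish. For $|\bx|\leq1$ write
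\[
gu(-\bx)=u(-\psi(\bx))\zeta(\bx)s(\by(\bx)),\qquad\zeta(\bx)\in Z.
\]
For small $g$ the map $\psi$ is bi-Lipschitz, and $\zeta$ is continuous and uniformly close to $1$. By \eqref{eq:dani},
\begin{equation}\label{eq:entry}
\Theta_d\big(\bx_0+e^{-t_0}\psi(\bx)\big)=\liminf_{t\to\infty}f\big(\zeta(\bx)a^tu(\bx)p\big).
\end{equation}
We take $g$ so small that $m(\zeta(\bx)z_1Y)<\eps$, and that $f(\zeta(\bx)\Lambda)>\eps$ whenever $\Lambda$ is within $3\delta$ of $Y$.

We build chains from $p$. Fix a large $n$. At a regular stage, form a block with a $0$-connector for each $q\in\cE_n$, and keep the blocks of the most frequent length. There are at least $e^{hn}/\ell$ of them, and their length is at most $n+\ell$.

Let $\delta>\delta_i\to0$, and let $\delta_i'$ be given by Lemma~\ref{lem:connect}. The $i$th exceptional piece has three parts.
\begin{enumerate}[(1)]
\item Use a $0$-connector to enter $J_{\delta_i'}Y$. Let $\bx'$ be the address of the chain so far.
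\item Let $\tau$ be the first parameter with $m(\zeta(\bx')z_\tau Y)=\eps$. Use a $\tau$-connector with $\delta_i$ in place of $\delta$, and with $\delta''=\delta'$.
\item Make $i$ steps without jumps.
\end{enumerate}
The length of this piece is bounded in terms of $i$ alone. So we can insert the exceptional stages sparsely enough for Lemma~\ref{lem:cantor}. The addresses then form a set of dimension at least $(hn-\log\ell)/(n+\ell)$.

Let $\bx$ be one of these addresses. Outside the parts (2), the true orbit is within $3\delta$ of $Y$, so the function in \eqref{eq:entry} exceeds $\eps$. During the $i$th part (2), the true orbit is within $2\delta_i+2\delta e^{-i}$ of the chain, by \eqref{eq:shadow}. Also $\zeta(\bx')\to\zeta(\bx)$ as $i\to\infty$. Hence the minimum of the function over this part is $\eps+o(1)$, and the lower limit in \eqref{eq:entry} equals $\eps$. Letting $n\to\infty$ gives $D(\eps)\geq h$. \qed

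\section{Proof of Theorem~\ref{thm:cont}}\label{sec:cont}

By Proposition~\ref{prop:structure}, $k$ divides $d+1$ and $k-1\geq h>b_d$. So $k=d+1$. Thus $V^\pm=\R^d$, and $\fz_M$ is the whole Lie algebra of $Z$. Recall that $\eps=m(Y)$.

\subsection{Typical orbits approach the level slowly}
Let $r$ be small. If $q\in Y$ and $f(q)<\eps+r$, then $q$ contains a vector $v$ of bounded length with $\eps\leq F(v)<\eps+r$. In particular $|v_+|\asymp1$. Along a stable leaf we have
\[
F(s(\by)v)=\|v_+\|\,|v_-+\by\cdot v_+|^{1/d}.
\]
So in each atom of $\cA_0^-$, the set $Y\cap\{f<\eps+r\}$ lies in $O(1)$ slabs of width $O(r)$. Let $\Omega$ be a regular set of positive measure, and let $\eta\in(0,1)$. By \eqref{eq:slab} and (R3), for large $T$,
\[
\nu\{p\in\Omega:f(a^tp)<\eps+e^{-\eta T}\text{ for some }|t|\leq T\}\ll Te^{-\kappa\eta T}.
\]
By Borel--Cantelli and Egorov we may shrink $\Omega$ so that, uniformly for $p\in\Omega$,
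\begin{equation}\label{eq:margin}
f(a^tp)\geq\eps+e^{-o(T)}\qquad(|t|\leq T).
\end{equation}
In particular $f(a^tp)\geq\eps+ce^{-|t|}$ for all $t$, where $c>0$ depends only on $\Omega$.

\subsection{Closing up}
Let $A$ and $\Omega'$ be given by Proposition~\ref{prop:steer}. Choose a large $n_1$, and put
\[
n_{i+1}=\lceil1.1n_i\rceil,\qquad t_i=A(n_1+\dots+n_{i-1})\leq10An_i.
\]
Choose $B\subset\Omega'$ of positive measure and of diameter at most $e^{-4n_1}$. Let $B^*$ be the $e^{-4n_1}$-neighbourhood of $B$ in $\cX$. Fix a small $\eta>0$.

By ergodicity, $\nu(B\cap a^{-T}B)\geq\nu(B)^2/2$ for arbitrarily large $T$. By Katok's entropy formula \cite[Theorem 1.1]{Katok}, covering a set of measure bounded below requires at least $e^{hT-o(T)}$ Bowen $(T,\theta)$-balls. On the other hand, $Y$ is covered by $O(e^{d\eta T})$ Bowen $(\lfloor\eta T\rfloor,\theta/2)$-balls. So for large such $T$ there is a set
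\[
\cE\subset B\cap a^{-T}B,\qquad\#\cE\geq e^{(h-(d+1)\eta)T},
\]
any two points of which are $\theta$ apart at some time in $[\eta T,T]$.

Given $\Lambda\in B^*$ and $p\in\cE$, we build a chain of length $T$ from $\Lambda$. After an initial jump, $\Lambda$ follows $p$ with offset and lag $O(e^{-4n_1})$. Suppose that at time $t_i$ the chain follows $a^{t_i}p$ with offset $z$, where $|z|\leq e^{-2.2n_i}$, and with lag at most $e^{-3n_i}$. Apply Proposition~\ref{prop:steer} with $n=n_i$ and $X=-\log z$. At time $t_{i+1}$ the offset is within $O(e^{-2.5n_i})$ of $1$ and the lag is $O(e^{-4n_i})$. So the same bounds hold with $i+1$ in place of $i$.

Stop at the last $j$ with $t_j\leq\eta T$, and make no further jumps. Since $n_j\gg\eta T$, the chain ends in $B^*$. The chains attached to distinct points of $\cE$ become $\theta/2$ apart. Use these chains as the regular stages in Lemma~\ref{lem:cantor}. The addresses then have dimension at least $h-(d+1)\eta$.

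\subsection{The margin along the true orbits}
Consider a true orbit at time $t\in[0,T)$ of one of its pieces, and let $p\in\cE$ be the point attached to that piece. The jumps of all later pieces contribute $O(e^{-n_1-(T-t)})$ to \eqref{eq:shadow}.

If $t_i\leq t<t_{i+1}$ with $i<j$, the true orbit is within $O(e^{-n_i})$ of $a^t\Omega$. There $f\geq\eps+e^{-o(n_i)}$, by \eqref{eq:margin}.

If $t\geq t_j$, the true orbit is within $O(e^{-n_j}+e^{-n_1-(T-t)})$ of $a^tp$. As $a^Tp\in\Omega$, we have
\[
f(a^tp)-\eps\geq\max\{e^{-o(T)},\,ce^{-(T-t)}\}.
\]

Take first $n_1$ and then $T$ large. In both cases the true orbit keeps at least half of the stated margin over $\eps$. So all true orbits lie in $\{f\geq\eps'\}$ for a single $\eps'>\eps$. Lemma~\ref{lem:upper} gives $H(\eps+)\geq H(\eps')\geq h-(d+1)\eta$, and we let $\eta\to0$. \qed

\section{Further remarks}\label{sec:further}

The hypothesis $h>b_d$ was used only to obtain $k=d+1$. So the proof also describes any discontinuity that Theorem~\ref{main} leaves possible. Suppose that $D$ is discontinuous at $\eps$. Then every ergodic measure of maximal entropy on $\cX_\eps$ is carried by lattices that are modules over an order in a number field $K$, where $[K:\Q]$ divides $d+1$ and $1<[K:\Q]<d+1$.

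For such a measure the offset also drifts in the group $S$. Lemma~\ref{lem:connect} controls this drift, which is why parts (i) and (ii) of Theorem~\ref{main} hold in every dimension. However, it gives no rate, and \S\ref{sec:cont} needs an exponential one. We do not know whether such discontinuities occur. The first case left open is $d=3$, in the range $D\leq1$.

\end{document}
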